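\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\av}[1]{\Big\langle #1\Big\rangle_{\cH_{2g+1}}}
\allowdisplaybreaks

\begin{document}
\title[M\"obius-twisted moments]{Square-root cancellation in M\"obius-twisted moments of quadratic Dirichlet $L$-functions in function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the M\"obius function is orthogonal to every power of the central value of quadratic Dirichlet $L$-functions over $\F_q[x]$, with square-root cancellation up to an exponential factor independent of $q$. The sum of $\mu(D)L(\frac12,\chi_D)^k$ over monic square-free $D$ of degree $n$ is $O_{k,q}(n^{\sqrt q}\,2^{kn}q^{n/2})$, and a similar bound holds for the quadratic twists of any tame pure Galois representation. As an application, we obtain the negative moments of every order with the error term predicted by the Ratios Conjecture, for a fixed shift and $q$ fixed and large.
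\end{abstract}
\maketitle

\section{Introduction}

The conjectures on moments of $L$-functions have two parts: they give the main terms, and they predict how much cancellation there is in what remains. This paper is about the second part, for quadratic Dirichlet $L$-functions over function fields. Let $\cH_n$ be the set of monic, square-free polynomials of degree $n$ in $\F_q[x]$, with $q$ odd. Together with the moments $I_k(g)$ we consider their twists by the M\"obius function,
\[
I_k(g)=\frac{1}{|\cH_{2g+1}|}\sum_{D\in\cH_{2g+1}}L(\tfrac12,\chi_D)^k,\qquad
J_k(g)=\frac{1}{|\cH_{2g+1}|}\sum_{D\in\cH_{2g+1}}\mu(D)L(\tfrac12,\chi_D)^k,
\]
as $g\to\infty$. The family has about $q^{2g}$ members, so square-root cancellation means an error of size about $q^{-g}$.

Over the rationals, asymptotic formulas are known for the first four moments, by work of Jutila \cite{J}, Soundararajan \cite{S}, and Shen and Stucky \cite{SS}. The higher moments are predicted by random matrix theory \cite{KS}, by the recipe of \cite{CFKRS}, and by multiple Dirichlet series \cite{DGH}.

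Over $\F_q[x]$, the first moment is due to Andrade and Keating \cite{AK}, and the next three to Florea \cite{F23,F4}. The general conjecture was formulated in \cite{AK2}. Bui and Florea \cite{BF} recovered its leading term from a hybrid Euler--Hadamard product in the manner of \cite{GHK}. The conjecture is now a theorem when $q$ is large in terms of $k$, by the homological stability results of Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} and Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW}. Wang \cite{W} extended their method to ratios. These theorems save a small power of $|D|$.

Square-root cancellation fails for $I_k(g)$ itself. Diaconu \cite{D} found a term of relative size $q^{-g/2}$ in the third moment, and Diaconu and Twiss \cite{DT} predict infinitely many secondary terms when $k\geq4$. None of these terms is expected in the following two problems.

\begin{conjecture}\label{conj}
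For any $k\in\mathbb{N}$ we have $J_k(g)\ll_\varepsilon q^{-g+\varepsilon g}$. For any $m\in\mathbb{N}$ and fixed $0<\beta<1/4$ we have
\[
\frac{1}{|\cH_{2g+1}|}\sum_{D\in\cH_{2g+1}}L(\tfrac12+\beta,\chi_D)^{-m}=\mathcal{A}_m(\beta)+O_\varepsilon\big(q^{-g+\varepsilon g}\big),
\]
where
\[
\mathcal{A}_m(\beta)=\prod_{P}\bigg(1+\bigg(1+\frac1{|P|}\bigg)^{-1}\sum_{j\geq1}\binom{m}{2j}\frac{1}{|P|^{j(1+2\beta)}}\bigg).
\]
\end{conjecture}

The first statement is the M\"obius randomness principle in its strong form. The second is the case without numerators of the Ratios Conjecture \cite{CFZ,AK2}.

Towards the first statement, the vanishing criterion of Ellenberg and Shusterman \cite{ES} applies to the braid representations behind $J_k(g)$ and leads to a bound $C_k^gq^{-g/3}$. Ma \cite{Ma} improves such exponents from a computation with finitely many strands, and he comes close to square-root cancellation for twists by characters of large order. The M\"obius function corresponds to a character of order two, and no single finite computation gives the square-root exponent. Towards the second statement, negative moments were bounded by Bui, Florea and Keating \cite{BFK} and evaluated by Florea \cite{Fneg}, with a saving that degenerates as the shift decreases. They are also covered by \cite{W}.

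In this paper we prove the first statement for every $k$ up to a factor $4^{kg}$, and we deduce the second, with no loss, whenever $q^\beta\geq4m$. Our main tool is a theorem showing that the relevant homology of the braid group on $n$ strands lies within $O(n/\log n)$ of the middle degree. The results require $q$ to be large in terms of the order of the moment. They do not settle the conjectures of \cite{AK2,BF} for all $k$ over a single finite field.

\section{Statements of results}

We fix an odd prime power $q$. Let $\mathcal{M}$ be the set of monic polynomials in $\F_q[x]$ and $\cH$ the set of square-free ones. We reserve the letter $P$ for monic irreducible polynomials. We write $d(f)$ for the degree of $f$, $|f|=q^{d(f)}$ for its norm, $\omega(f)$ for its number of distinct prime factors and $\mathrm{rad}(f)$ for their product. The average of a function $F$ over $\cH_{2g+1}$ is denoted by $\langle F\rangle_{\cH_{2g+1}}$. Implied constants may depend on $q$ and on the fixed parameters $k$, $m$, $\beta$ and $c$.

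Our main result is the following.

\begin{theorem}[M\"obius-twisted moments]\label{main}
For any $k\in\mathbb{N}$ we have
\[
\av{\mu(D)L(\tfrac12,\chi_D)^k}\ll g^{\sqrt q-1}\,4^{kg}q^{-g}.
\]
\end{theorem}

This saves a power as soon as $q>4^k$, and it is $O(q^{-g+\varepsilon g})$ as soon as $q^{\varepsilon}>4^{k}$. Thus every term of $I_k(g)$ above this size, secondary terms included, is shared equally between the $D$ with an even and with an odd number of prime factors.

In Section 5 we prove a more general estimate, with explicit constants. The terminology is recalled in Section 3.

\begin{theorem}\label{general}
Let $\rho$ be a $k$-dimensional Galois representation of $\F_q(x)$ which is pure of weight $0$ and tamely ramified at every place, and let $\mathfrak{c}\in\mathcal{M}$ be the finite part of its conductor. Let $\ell\in\mathcal{M}$ be divisible by $\mathrm{rad}(\mathfrak{c})$, and put $r=d(\mathrm{rad}(\ell))$. Then for all integers $m,n\geq1$ and all $|u|\leq q^{-1/2}$ we have
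\[
\bigg|\sum_{D\in\cH_n}(-m)^{\omega(D)}\chi_D(\ell)\cL(u,\rho\otimes\chi_D)\bigg|
\leq 3^k2^{d(\mathfrak{c})}\binom{n+r+\sqrt q-1}{n}(2^km)^nq^{n/2}.
\]
\end{theorem}

Theorem \ref{main} is the case where $\rho$ is trivial, $\ell=1$, $m=1$ and $u=q^{-1/2}$. In characteristic at least $5$ we may also take for $\rho$ a sum of copies of the normalized Tate module of an elliptic curve over $\F_q(x)$. This bounds all the M\"obius-twisted moments of its quadratic twists.

The weight $(-m)^{\omega(D)}$ is the coefficient of $D$ in the $m$-th power of the reciprocal of the zeta function. In Section 6 we combine this observation with quadratic reciprocity.

\begin{theorem}[Negative moments]\label{negative}
Let $q\equiv1\pmod 4$, $m\in\mathbb{N}$ and $0<\beta\leq1/4$. Suppose that $q^\beta\geq4m$. Then we have
\[
\av{L(\tfrac12+\beta,\chi_D)^{-m}}=\mathcal{A}_m(\beta)+O\bigg(\Big(\frac{4m}{q^\beta}\Big)^{2g}q^{-g}\bigg).
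\]
\end{theorem}

The error term is $O(q^{-g})$, and it goes beyond square-root cancellation when $q^\beta>4m$.

The uniformity in $\ell$ also allows us to treat the hybrid product $L(\frac12,\chi_D)=P_X(\chi_D)Z_X(\chi_D)$ of \cite{BF}, in which
\[
P_X(\chi_D)=\exp\bigg(\sum_{P}\sum_{1\leq j\leq X/d(P)}\frac{\chi_D(P)^j}{j|P|^{j/2}}\bigg).
\]
The next theorem is proved in Section 7. Its range of $X$ is that of the conjectures in \cite{BF}.

\begin{theorem}\label{hadamard}
Let $0<c<2$ and $X\leq(2-c)\log g/\log q$. For any $k\in\mathbb{N}$ we have
\[
\av{\mu(D)Z_X(\chi_D)^k}\ll_\varepsilon\big(1-q^{-c/4}\big)^{-2g}4^{kg}q^{-g+\varepsilon g}.
\]
\end{theorem}

All of these results rest on a theorem about the braid group $B_n$, with standard generators $\sigma_1,\ldots,\sigma_{n-1}$. Let $U_n=\Q^n$ be the unreduced Burau representation at $-1$, so that
\begin{equation}\label{burau}
\sigma_ie_i=2e_i+e_{i+1},\qquad \sigma_ie_{i+1}=-e_i,\qquad \sigma_ie_j=e_j\quad(j\neq i,i+1).
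\end{equation}
Let $\wedge U_n$ be its exterior algebra, and let $E_n=\mathrm{sgn}\otimes(\Q^m)^{\otimes n}$, on which $B_n$ acts through the symmetric group. For an integer $N\geq2$ put
\[
\pi_N(j)=\frac1j\sum_{d|j}\mu(d)N^{j/d}.
\]

\begin{theorem}\label{homology}
Let $k,m\geq1$ and $N=2^km$. Then
\[
h(n,e):=\dim H_{n-e}\big(B_n,E_n\otimes(\wedge U_n)^{\otimes k}\big)
\]
is at most the coefficient of $y^ez^n$ in $\prod_{j\geq1}(1+yz^j)^{\pi_N(j)}$.
\end{theorem}

\begin{remark}\emph{When $N$ is a prime power, this coefficient counts the monic square-free polynomials of degree $n$ over $\F_N$ with $e$ prime factors. In general $\sum_{j\leq t}\pi_N(j)\leq2N^t$, so $h(n,e)\neq0$ forces $e\leq2N^t+n/t$ for every $t>0$. Taking $N^t=\sqrt n$ gives $e\ll_N n/\log n$.}
\end{remark}

Theorem \ref{homology} is proved in Section 4. By Ellenberg, Tran and Westerland \cite{ETW}, the groups in question form the cohomology of a quantum shuffle algebra. We construct an integral form of this algebra whose reduction modulo $2$ is a polynomial ring, and the cohomology of a polynomial ring is an exterior algebra. The integral form is modelled on Lusztig's divided powers \cite{L}, and the map showing that the reduction is a domain is a version of Feigin's homomorphism (see \cite{B}). Twisted Betti numbers have been bounded by reduction modulo a prime in other settings, for instance by Papadima and Suciu \cite{PS}.

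\section{Background in function fields}

We collect here the facts we need about $L$-functions, \'etale cohomology and Hopf algebras.

\subsection{Quadratic twists over function fields}

For $D\in\cH$ let $\chi_D(f)=\big(\frac Df\big)$ be the Jacobi symbol. If $\chi$ is the quadratic character of $\F_q$, then for $f\in\mathcal{M}$
\begin{equation}\label{resultant}
\chi_D(f)=\chi\Big(\prod_{f(\alpha)=0}D(\alpha)\Big),
\end{equation}
where the roots are counted with multiplicity. If $q\equiv1\pmod4$, quadratic reciprocity gives $\big(\frac Df\big)=\big(\frac fD\big)$. With $u=q^{-s}$ we write
\[
L(s,\chi_D)=\cL(u,\chi_D)=\prod_P\big(1-\chi_D(P)u^{d(P)}\big)^{-1}.
\]
For $D\neq1$ this is a polynomial of degree $d(D)-1$. By Weil's theorem it has no zeros in $|u|<q^{-1/2}$.

Fix a prime $\lambda\nmid q$ and an isomorphism $\overline{\Q}_\lambda\cong\mathbb{C}$. By a Galois representation $\rho$ we mean a lisse $\overline{\Q}_\lambda$-sheaf on a non-empty open subset of $\mathbb{A}^1_{\F_q}$. It is pure of weight $0$ if all its Frobenius eigenvalues have absolute value $1$. Let $\mathcal{F}$ be its direct image on $\mathbb{A}^1$. If $\rho$ is tame of dimension $k$, the exponent of $P$ in $\mathfrak{c}$ is $k$ minus the dimension of the stalk of $\mathcal{F}$ at $P$. We denote by $\cL(u,\rho\otimes\chi_D)$ the Euler product of the twist over the finite places.

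Let $\mathcal{K}_D$ be the quadratic Kummer sheaf of $D(x)$, extended by zero to $\mathbb{A}^1$. Suppose that $\rho$ is tame, $n\geq1$, and $D\in\cH_n$ is coprime to $\mathfrak{c}$. Then $\mathcal{F}\otimes\mathcal{K}_D$ has no sections with finite support, and inertia at a root of $D$ acts by $-1$, so its $H^0_c$ and $H_c^2$ vanish. The trace formula and the Euler characteristic formula give
\begin{equation}\label{det}
\cL(u,\rho\otimes\chi_D)=\sum_{a\geq0}(-u)^a\,\mathrm{tr}\big(\mathrm{Frob}_q,\wedge^a\mathcal{V}_D\big),\qquad
\mathcal{V}_D=H^1_c\big(\mathbb{A}^1_{\overline{\F}_q},\mathcal{F}\otimes\mathcal{K}_D\big),
\end{equation}
and
\begin{equation}\label{rank}
\dim\mathcal{V}_D=k(n-1)+d(\mathfrak{c}).
\end{equation}

\subsection{Preliminary lemmas}

The first lemma combines the Grothendieck--Lefschetz trace formula with Deligne's theorem \cite[Th\'eor\`eme 3.3.1]{De}.

\begin{lemma}\label{deligne}
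Let $\mathcal{G}$ be a sheaf, mixed of weights at most $a$, on a variety $Y$ over $\F_q$. Then
\[
\bigg|\sum_{D\in Y(\F_q)}\mathrm{tr}(\mathrm{Frob}_q,\mathcal{G}_D)\bigg|\leq\sum_iq^{(a+i)/2}\dim H^i_c\big(Y_{\overline{\F}_q},\mathcal{G}\big).
\]
\end{lemma}

The second is the specialization theory of tame sheaves; see \cite[Expos\'e XIII]{SGA1}, \cite[Expos\'e XIII, 2.1.11]{SGA7} and \cite[Section 4.7]{Katz}. In part (1), tameness along $Z$ is automatic because of the assumption on $S$.

\begin{lemma}\label{special}
Let $S$ be a regular connected scheme on which $\lambda$ is invertible and whose generic point has characteristic zero. Let $\overline{Y}\to S$ be smooth and proper, let $Z$ be a relative normal crossings divisor, and put $Y=\overline{Y}\setminus Z$.
\begin{enumerate}
\item If $\mathcal{G}$ is lisse on $Y$, then its higher direct images with compact support are lisse on $S$. If moreover $\overline{Y}$ is a relative curve, then the direct image of $\mathcal{G}$ on $\overline{Y}$ is lisse along $Z$ and commutes with base change.
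\item If $S$ is the spectrum of the Witt ring of $\overline{\F}_q$, then every tame lisse sheaf on the special fibre of $Y$ extends to a lisse sheaf on $Y$.
\end{enumerate}
\end{lemma}

Now let $M$ be a finite-dimensional vector space over $\Q$ with a braiding, that is, an automorphism of $M\otimes M$ which defines an action of $B_n$ on $M^{\otimes n}$ for every $n$. Let
\[
\sigma:M^{\otimes a}\otimes M^{\otimes b}\to M^{\otimes b}\otimes M^{\otimes a}
\]
be the action of the positive braid that moves the first $a$ strands past the last $b$. Let $T=\bigoplus_nM^{\otimes n}$ be the tensor algebra, and multiply in $T\otimes T$ by using $\sigma$ to exchange the two middle factors. The algebra homomorphism $\Delta:T\to T\otimes T$ with $\Delta(w)=w\otimes1+1\otimes w$ for $w\in M$ is coassociative. Its component $M^{\otimes(a+b)}\to M^{\otimes a}\otimes M^{\otimes b}$ is the sum of the actions of $\binom{a+b}{a}$ braids.

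For a connected graded coalgebra $T$, the cobar complex in degree $n$ is
\[
C^e(T)_n=\bigoplus_{\substack{n_1+\cdots+n_e=n\\ n_i\geq1}}T_{n_1}\otimes\cdots\otimes T_{n_e}.
\]
Its differential is the alternating sum of the reduced coproducts of the factors. Over a field $K$, its cohomology is the degree $n$ part of $\mathrm{Ext}^e_A(K,K)$, where $A$ is the graded dual algebra. For the tensor algebra, $A$ is the quantum shuffle algebra of $M^*$, so \cite[Theorem 1.3]{ETW} reads as follows.

\begin{lemma}\label{etw}
We have $H_{n-e}(B_n,\mathrm{sgn}\otimes M^{\otimes n})\cong H^e\big(C^\bullet(T)_n\big)$.
\end{lemma}

Finally we need Borel's structure theorem \cite[Theorem 7.11]{MM}.

\begin{lemma}\label{borel}
A connected graded commutative Hopf algebra over $\F_2$, finite-dimensional in each degree, is isomorphic as a graded algebra to a tensor product of algebras with one generator. In particular, if it is a domain, then it is a polynomial ring on homogeneous generators.
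\end{lemma}

\section{Homology of the braid groups}

\subsection{The braiding}

Let $W=\Z w_0\oplus\Z w_1$. We identify $W^{\otimes n}$ with $\wedge\Z^n$ by sending $w_{i_1}\otimes\cdots\otimes w_{i_n}$ to the product, in increasing order, of the $e_j$ with $i_j=1$. By \eqref{burau}, $\sigma_i$ acts on the factors $i$ and $i+1$ by the map $R$ which fixes $w_0\otimes w_0$ and $w_1\otimes w_1$ and satisfies
\[
R(w_1\otimes w_0)=2w_1\otimes w_0+w_0\otimes w_1,\qquad R(w_0\otimes w_1)=-w_1\otimes w_0.
\]
Let $\tau$ denote the usual flip of two tensor factors. We read off two properties of $R$:
\begin{enumerate}
\item[(a)] $R\equiv\tau\pmod 2$;
\item[(b)] $R$ and $\tau$ have the same fixed vectors.
\end{enumerate}
Both also hold for $\Z^m$ with the braiding $\tau$.

Let $M=W^{\otimes k}\otimes\Z^m$, with the tensor product of these $k+1$ braidings. It has rank $N$, and
\begin{equation}\label{identify}
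\mathrm{sgn}\otimes M^{\otimes n}\otimes\Q\cong E_n\otimes(\wedge U_n)^{\otimes k}.
\end{equation}
From now on $T$ is the tensor algebra of $M\otimes\Q$.

Write $\Gamma^a(W)\subset W^{\otimes a}$ for the lattice of symmetric tensors. By (b), it is exactly the lattice of $B_a$-invariants. Put
\[
S_a=\Gamma^a(W)^{\otimes k}\otimes\Gamma^a(\Z^m)\subset M^{\otimes a}.
\]
This is a direct summand of $M^{\otimes a}$ as an abelian group, $B_a$ acts trivially on it, and $S_1=M$.

\begin{lemma}\label{blocks}
We have $(\sigma-\tau)(S_a\otimes S_b)\subset2(S_b\otimes S_a)$.
\end{lemma}
\begin{proof}
The braid defining $\sigma$ conjugates $B_a\times B_b$ to $B_b\times B_a$. On $W^{\otimes(a+b)}$ it therefore maps the invariants of the first group to the invariants of the second, that is, $\Gamma^a(W)\otimes\Gamma^b(W)$ to $\Gamma^b(W)\otimes\Gamma^a(W)$. The same holds for $\Z^m$. Hence $\sigma$, like $\tau$, maps $S_a\otimes S_b$ to $S_b\otimes S_a$.

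By (a), the image of $\sigma-\tau$ also lies in $2M^{\otimes(a+b)}$. The lemma follows because $S_b\otimes S_a$ is a direct summand of $M^{\otimes(a+b)}$.
\end{proof}

\subsection{An integral form with divided powers}

Let $\mathcal{O}$ be the subring of $T$ generated by the lattices $S_a/a!$ for $a\geq0$. Its graded piece $\mathcal{O}_n$ is finitely generated and contains $M^{\otimes n}$, so it is a lattice of rank $N^n$ in $T_n$.

Let $b_1,\ldots,b_m$ be the basis of $\Z^m$, and let $\mathbf{t}$ denote a set of $2k+m$ commuting variables $t_{i,0}$, $t_{i,1}$, $t_j$. Put
\[
\xi(\mathbf{t})=\bigotimes_{i=1}^k\big(t_{i,0}w_0+t_{i,1}w_1\big)\otimes\Big(\sum_{j=1}^mt_jb_j\Big)\in M[\mathbf{t}].
\]
The non-zero coefficients of $\xi(\mathbf{t})^{a}\in M^{\otimes a}[\mathbf{t}]$ are the tensor products of orbit sums of basis tensors under the symmetric group, so they form a basis of $S_a$. Thus $\mathcal{O}$ is the ring generated by the coefficients of the power series
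\[
\exp\xi(\mathbf{t})=\sum_{a\geq0}\frac{\xi(\mathbf{t})^a}{a!}.
\]

\begin{lemma}\label{lattice}
We have $\Delta(\mathcal{O})\subset\mathcal{O}\otimes\mathcal{O}$. With the induced coproduct, $\overline{\mathcal{O}}=\mathcal{O}/2\mathcal{O}$ is an ordinary connected graded bialgebra over $\F_2$, and $\exp\xi(\mathbf{t})$ is group-like.
\end{lemma}
\begin{proof}
Every braid fixes $\xi^{a+b}$, so the $(a,b)$-component of $\Delta(\xi^{a+b})$ is $\binom{a+b}a\xi^a\otimes\xi^b$. In other words,
\begin{equation}\label{grouplike}
\Delta(\exp\xi)=\exp\xi\otimes\exp\xi.
\end{equation}
In particular $\Delta$ maps the generators of $\mathcal{O}$ into $\mathcal{O}\otimes\mathcal{O}$.

To move a product of generators past another such product, we apply $\sigma$ repeatedly to two adjacent factors $S_a/a!$ and $S_b/b!$. By Lemma \ref{blocks}, each step is a map between tensor products of these lattices and is congruent to the flip modulo $2$. Composing the steps gives
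\[
(\sigma-\tau)(\mathcal{O}\otimes\mathcal{O})\subset2(\mathcal{O}\otimes\mathcal{O}).
\]
So $\mathcal{O}\otimes\mathcal{O}$ is a subring of $T\otimes T$, and it contains $\Delta(\mathcal{O})$. Modulo $2$ its product is the usual product of $\overline{\mathcal{O}}\otimes\overline{\mathcal{O}}$, and the lemma follows.
\end{proof}

Let $A$ be the graded dual of $\overline{\mathcal{O}}$. It is a connected graded bialgebra, hence a Hopf algebra, and $\dim A_n=N^n$.

\begin{lemma}\label{polynomial}
The algebra $A$ is a polynomial ring over $\F_2$ with $\pi_N(j)$ generators of degree $j$ for each $j\geq1$.
\end{lemma}
\begin{proof}
Take $L$ disjoint sets of variables $\mathbf{t}_1,\ldots,\mathbf{t}_L$ and put
\[
G_L=\exp\xi(\mathbf{t}_1)\cdots\exp\xi(\mathbf{t}_L)\in\overline{\mathcal{O}}[[\mathbf{t}_1,\ldots,\mathbf{t}_L]].
\]
In an ordinary bialgebra a product of group-like elements is group-like. Hence
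\[
A\to\F_2[\mathbf{t}_1,\ldots,\mathbf{t}_L],\qquad\phi\mapsto\phi(G_L)
\]
is a ring homomorphism.

The space $\overline{\mathcal{O}}_n$ is spanned by products of at most $n$ coefficients of $\exp\xi$. When $n\leq L$, each of these products is a coefficient of $G_L$. So the homomorphism is injective on $A_0\oplus\cdots\oplus A_L$. As $L$ is arbitrary, $A$ is commutative and has no zero divisors. By Lemma \ref{borel} it is a polynomial ring.

If there are $r_j$ generators of degree $j$, then comparing Hilbert series gives $\prod_j(1-z^j)^{-r_j}=(1-Nz)^{-1}$. Taking logarithms, we get $\sum_{j|n}jr_j=N^n$, and so $r_j=\pi_N(j)$.
\end{proof}

\subsection{Proof of Theorem \ref{homology}}

The cobar complex $C^\bullet(\mathcal{O})_n$ is a complex of finitely generated free abelian groups. Tensoring it with $\Q$ gives $C^\bullet(T)_n$, and reducing it modulo $2$ gives $C^\bullet(\overline{\mathcal{O}})_n$. The rank of an integer matrix cannot increase on reduction modulo $2$. Therefore, by \eqref{identify} and Lemma \ref{etw},
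\[
h(n,e)=\dim_{\Q}H^e\big(C^\bullet(T)_n\big)\leq\dim_{\F_2}H^e\big(C^\bullet(\overline{\mathcal{O}})_n\big)=\dim_{\F_2}\mathrm{Ext}^e_A(\F_2,\F_2)_n.
\]
By Lemma \ref{polynomial} and the Koszul resolution, the last dimension is the number of sets of $e$ distinct generators of $A$ whose degrees add up to $n$. This is the stated coefficient.\qed

\subsection{The reduced Burau representation}

For $n\geq1$ the linear form $\varphi$ on $U_n$ with $\varphi(e_i)=(-1)^i$ is invariant. Let $V_n$ be its kernel. In the basis $\delta_i=e_i+e_{i+1}$ we have
\begin{equation}\label{picard}
\sigma_i\delta_{i\pm1}=\delta_{i\pm1}\mp\delta_i,\qquad\sigma_i\delta_j=\delta_j\quad(j\neq i\pm1).
\end{equation}
These are the Picard--Lefschetz formulas for a chain of $n-1$ vanishing cycles. (The opposite sign convention amounts to replacing $\delta_i$ by $(-1)^i\delta_i$.) So $V_n$ is the monodromy representation on $H^1_c\cong H_1$ of the affine double cover of $\mathbb{C}$ defined by $\sqrt{D(x)}$, as $D$ runs over the monic square-free complex polynomials of degree $n$.

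\begin{lemma}\label{reduced}
For $n\geq1$ and real $y>1$ we have
\[
\sum_ey^e\dim H_{n-e}\big(B_n,E_n\otimes(\wedge V_n)^{\otimes k}\big)\leq\Big(1-\frac1y\Big)^{-k}\binom{n+y-1}{n}N^n.
\]
\end{lemma}
\begin{proof}
As a series in $z$, $1+yz^j$ is bounded coefficient by coefficient by $(1-z^j)^{-y}$. So the product in Theorem \ref{homology} is bounded in the same way by $(1-Nz)^{-y}$, and
\begin{equation}\label{weighted}
\sum_ey^eh(n,e)\leq\binom{n+y-1}{n}N^n.
\end{equation}

Contraction with $\varphi$ gives an exact sequence of representations
\[
\cdots\to\wedge^{a+2}U_n\to\wedge^{a+1}U_n\to\wedge^aV_n\to0.
\]
For $\mathbf{a}\in\Z_{\geq0}^k$ write $\wedge^{\mathbf{a}}=\wedge^{a_1}\otimes\cdots\otimes\wedge^{a_k}$ and $|\mathbf{a}|=\sum a_i$. The tensor product of $k$ such sequences is a resolution of $\wedge^{\mathbf{a}}V_n$, and its spectral sequence shows that
\[
\dim H_{n-e}\big(B_n,E_n\otimes\wedge^{\mathbf{a}}V_n\big)\leq\sum_{\mathbf{s}\in\Z_{\geq0}^k}\dim H_{n-e-|\mathbf{s}|}\big(B_n,E_n\otimes\wedge^{\mathbf{a}+\mathbf{1}+\mathbf{s}}U_n\big).
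\]
We multiply by $y^e$ and sum over $e$ and $\mathbf{a}$. Each $\mathbf{s}$ contributes at most $y^{-|\mathbf{s}|}$ times the left hand side of \eqref{weighted}, and summing over $\mathbf{s}$ completes the proof.
\end{proof}

\section{M\"obius-twisted moments}

In this section we prove Theorem \ref{general}. We keep the notation $N=2^km$, we put $y=\sqrt q$, and we denote by $\Sigma$ the sum to be estimated.

\subsection{The trace formula}

Let $Y$ be the variety of monic square-free polynomials of degree $n$ coprime to $\ell$. It is the space of unordered configurations of $n$ points on the affine line with the $r$ roots of $\ell$ removed. Only the $D\in Y(\F_q)$ contribute to $\Sigma$. We use three sheaves on $Y$.
\begin{itemize}
\item Let $\mathcal{E}$ be the sheaf attached to the representation $E_n$ of the symmetric group. Frobenius permutes the roots of $D$ in $\omega(D)$ cycles, so the trace function of $\mathcal{E}$ is $(-1)^n(-m)^{\omega(D)}$.
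\item Let $\mathcal{J}$ be the quadratic Kummer sheaf of the function $\prod_{\ell(\alpha)=0}D(\alpha)$. By \eqref{resultant}, its trace function is $\chi_D(\ell)$.
\item Let $\mathcal{V}$ be the first direct image with compact support of $\mathcal{F}\otimes\mathcal{K}_D$ along $\mathbb{A}^1\times Y\to Y$. Its stalks are the spaces $\mathcal{V}_D$ in \eqref{det}.
\end{itemize}
The first two have weight $0$. The sheaf $\mathcal{F}$ is mixed of weights at most $0$ by \cite[Lemme 1.8.1]{De}, so $\mathcal{V}$ is mixed of weights at most $1$, and $\wedge^a\mathcal{V}$ of weights at most $a$. We apply Lemma \ref{deligne} to each term of \eqref{det}. Since $|u|^aq^{a/2}\leq1$, we obtain
\begin{equation}\label{betti}
|\Sigma|\leq\sum_iy^i\dim H^i_c\big(Y_{\overline{\F}_q},\mathcal{G}\big),\qquad\mathcal{G}=\mathcal{E}\otimes\mathcal{J}\otimes\wedge\mathcal{V}.
\end{equation}

\subsection{Passing to characteristic zero}

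Lift the $r$ roots of $\ell$ to the Witt ring of $\overline{\F}_q$. This lifts $Y$, $\mathcal{E}$ and $\mathcal{J}$. By Lemma \ref{special}(2), $\rho$ extends to the lifted punctured line, and by part (1) its direct image is a lift of $\mathcal{F}$. Apply part (1) to $\mathbb{P}^1\times Y\to Y$, with the divisor formed by $\infty$ and the roots of $\ell D$. Together with the exact sequence for removing the roots of $\ell$, this shows that $\mathcal{V}$ lifts to a lisse sheaf.

The space of ordered configurations has a smooth compactification over the Witt ring whose boundary is a relative normal crossings divisor (compare \cite[Section 7]{EVW}). Indeed, for $r\geq2$ we may take the fibre of the map $\overline{M}_{0,n+r+1}\to\overline{M}_{0,r+1}$ of Knudsen's moduli spaces \cite{Kn} over the point given by the punctures and $\infty$. For $r=1$ the ordered space is $M_{0,n+2}\times\mathbb{G}_m$. For $r=0$ it is $M_{0,n+1}\times\mathbb{G}_m\times\mathbb{A}^1$, or $\mathbb{A}^1$ if $n=1$. In these cases we compactify each factor.

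We apply Lemma \ref{special}(1) to the pullback of $\mathcal{G}$ to the ordered space, take invariants under the symmetric group, and embed the Witt ring in $\mathbb{C}$. By the comparison with singular cohomology, the dimensions in \eqref{betti} equal those for the corresponding objects over $\mathbb{C}$.

So from now on $Y=\Conf_n(\mathbb{C}\setminus\{\alpha_1,\ldots,\alpha_r\})$. The sheaf $\mathcal{F}$ is the direct image on $\mathbb{C}$ of a local system of rank $k$ on the punctured plane, and the rank of $\mathcal{V}$ is still given by \eqref{rank}.

\subsection{Removing the punctures}

We reduce to Lemma \ref{reduced} by cutting the plane. This is a coarse form of the Fox--Neuwirth stratification of a punctured plane, for which see Hoang \cite{H}.

Choose disjoint parallel closed rays from the $\alpha_i$ to infinity. Let $Z$ be their union and let $\Omega=\mathbb{C}\setminus Z$. The open set $\Omega$ is simply connected, so it is homeomorphic to $\mathbb{C}$. The configurations with $j$ points in $\Omega$ and $j_i$ points on the $i$-th ray form a locally closed stratum
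\[
Y_{j,j_1,\ldots,j_r}\cong\Conf_j(\Omega)\times\mathbb{R}^{n-j},\qquad j+j_1+\cdots+j_r=n,
\]
with fundamental group $B_j$. The configurations with at most $j$ points in $\Omega$ form a closed subset of $Y$. Hence $\dim H^i_c(Y,\mathcal{G})$ is at most the sum of the corresponding dimensions for the strata.

\begin{lemma}\label{stratum}
For $j\geq1$, the restriction of $\mathcal{G}$ to $Y_{j,j_1,\ldots,j_r}$ is an iterated extension of $2^{d(\mathfrak{c})}N^{n-j}$ copies of $E_j\otimes(\wedge V_j)^{\otimes k}$.
\end{lemma}
\begin{proof}
Write $D=D_\Omega D_Z$ according to the position of the roots. A loop in $\Omega$ has winding number zero about every point of $Z$. It follows that $D_\Omega(x)$ has a continuous square root for $x\in Z$ and $D$ in the stratum, and that $D_Z(x)$ has one for $x\in\Omega$ and $D$ in the stratum. Taking $x=\alpha_i$, we see that $B_j$ acts trivially on $\mathcal{J}$. The restriction of $\mathcal{E}$ is a sum of $m^{n-j}$ copies of $E_j$.

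For $\mathcal{V}$ we use the exact sequence in compactly supported cohomology for $\mathbb{C}=\Omega\cup Z$, with coefficients in $\mathcal{F}\otimes\mathcal{K}_D$. The group $H^2_c(\Omega)$ vanishes because $j\geq1$. The group $H^0_c(Z)$ also vanishes. Indeed, a compactly supported section is zero near infinity and near each root of $D$, hence on each open ray, and $\mathcal{F}$ has no sections supported at the $\alpha_i$. We are left with
\[
0\to H^1_c(\Omega,\mathcal{F}\otimes\mathcal{K}_D)\to\mathcal{V}_D\to H^1_c(Z,\mathcal{F}\otimes\mathcal{K}_D)\to0.
\]
On $Z$ the factor $\mathcal{K}_{D_\Omega}$ is trivial throughout the stratum, so $B_j$ acts trivially on the last term. On $\Omega$ both $\mathcal{F}$ and $\mathcal{K}_{D_Z}$ are trivial, so the first term is a sum of $k$ copies of $H^1_c(\Omega,\mathcal{K}_{D_\Omega})$. A local system on a closed ray has no compactly supported cohomology. This group is therefore $H^1_c(\mathbb{C},\mathcal{K}_{D_\Omega})$, which is $V_j$ by \eqref{picard}.

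By \eqref{rank}, the trivial quotient has dimension $k(n-j)+d(\mathfrak{c})$. So $\wedge\mathcal{V}$ is an iterated extension of $2^{k(n-j)+d(\mathfrak{c})}$ copies of $\wedge(V_j^{\oplus k})\cong(\wedge V_j)^{\otimes k}$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{general}}

For any representation $F$ of $B_j$, Poincar\'e duality gives
\[
H^{n+e}_c\big(\Conf_j(\Omega)\times\mathbb{R}^{n-j},F\big)\cong H_{j-e}(B_j,F).
\]
Note that $(1-1/y)^{-1}\leq3$, as $q\geq3$. By Lemma \ref{stratum} and Lemma \ref{reduced}, a stratum with $j\geq1$ contributes at most
\[
3^k2^{d(\mathfrak{c})}\binom{j+y-1}{j}N^ny^n
\]
to the right hand side of \eqref{betti}. This also holds for $j=0$, since the stratum is then $\mathbb{R}^n$ and $\mathcal{G}$ has rank at most $2^{d(\mathfrak{c})}N^n$. Finally,
\[
\sum_{j+j_1+\cdots+j_r=n}\binom{j+y-1}{j}=\binom{n+r+y-1}{n},
\]
both sides being the coefficient of $z^n$ in $(1-z)^{-y-r}$. This proves Theorem \ref{general}, and with it Theorem \ref{main}.\qed

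\section{Negative moments}

We now prove Theorem \ref{negative}. Put $\theta=q^\beta/(4m)$, so that $1\leq\theta\leq q^{1/4}/4$. We shall continue the series
\[
G(u,v)=\sum_{D\in\cH}\cL(v,\chi_D)^{-m}u^{d(D)}
\]
to the region
\begin{equation}\label{region}
|u|\leq\theta q^{-1/2},\qquad|v|\leq q^{-1/2-\beta}.
\end{equation}

\subsection{Interchanging the two variables}

We first take $u$ and $v$ small, so that every series converges absolutely. Write $u_P=u^{d(P)}$ and $v_P=v^{d(P)}$. Let $A_P$ and $B_P$ be the even and odd parts of the polynomial $(1-v_P)^m$ in $v_P$.

We expand $\cL(v,\chi_D)^{-m}$ as a sum over $h\in\mathcal{M}$. By quadratic reciprocity,
\[
\sum_{D\in\cH}\chi_D(h)u^{d(D)}=\prod_{P\nmid h}\big(1+\chi_f(P)u_P\big),
\]
where $f$ is the product of the primes dividing $h$ to an odd power. Summing over the $h$ with a given $f$, we get
\[
G(u,v)=\sum_{f\in\cH}\prod_{P|f}B_P\prod_{P\nmid f}\big(A_P+\chi_f(P)u_P\big).
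\]

Define $\gamma_P$ and $\kappa_P$ by
\[
B_P=-mv_P(1-u_P^2)(1+\gamma_P),\qquad\kappa_P=\frac{A_P-1}{1-u_P^2}.
\]
For $z=\pm1$ we have $(A_P+zu_P)(1-zu_P)=(1-u_P^2)\big(1+\kappa_P(1-zu_P)\big)$. Since $\prod_P(1-u_P^2)=1-qu^2$, it follows that
\begin{align}\label{swap}
\frac{G(u,v)}{1-qu^2}=\sum_{f\in\cH}&(-m)^{\omega(f)}v^{d(f)}\cL(u,\chi_f)\prod_{P|f}(1+\gamma_P)\nonumber\\
&\times\prod_P\Big(1-\kappa_Pu_P\chi_f(P)+\kappa_P\chi_f(P^2)\Big).
\end{align}
In the region \eqref{region} the functions $\gamma_P$ and $\kappa_P$ are holomorphic. Using $\theta^2\leq q^{1/2}/16$ and $q^{2\beta}\geq16$, we have there
\begin{equation}\label{local}
\gamma_P\ll\big(16q^{1/2}\big)^{-d(P)},\qquad\kappa_P\ll(16q)^{-d(P)}.
\end{equation}

The term $f=1$ contributes
\begin{equation}\label{f1}
G_1(u,v)=\frac{1-qu^2}{1-qu}\prod_P\bigg(1+\frac{A_P-1}{1+u_P}\bigg)
\end{equation}
to $G(u,v)$, and the product converges uniformly in \eqref{region}.

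\subsection{Bounding the terms with $f\neq1$}

Write the last product in \eqref{swap} as $\sum_{\ell}\kappa(\ell)\chi_f(\ell)$. Here $\kappa$ is multiplicative, $\kappa(P)=-\kappa_Pu_P$, $\kappa(P^2)=\kappa_P$, and $\kappa$ vanishes on higher prime powers. Write also $\prod_{P|f}(1+\gamma_P)=\sum_{a|f}\gamma(a)$, with $\gamma(a)=\prod_{P|a}\gamma_P$, and put $f=aD$. The terms with $f\neq1$ in \eqref{swap} become
\begin{equation}\label{rest}
\sum_{a\in\cH}\gamma(a)(-m)^{\omega(a)}v^{d(a)}\sum_{\ell\in\mathcal{M}}\kappa(\ell)\chi_a(\ell)\sum_{\substack{n\geq0\\n+d(a)\geq1}}v^n\,\Sigma_n(a,\ell),
\end{equation}
where
\[
\Sigma_n(a,\ell)=\sum_{D\in\cH_n}(-m)^{\omega(D)}\chi_D(a^2\ell)\cL(u,\chi_{aD}).
\]
The factor $\chi_D(a^2)$ imposes the condition $(a,D)=1$.

We apply Theorem \ref{general} with $k=1$, $\rho=\chi_a$ and $\mathfrak{c}=a$. The sum $\Sigma_n(a,\ell)$ is a polynomial in $u$ of degree less than $n+d(a)$. By the maximum principle, enlarging the disc $|u|\leq q^{-1/2}$ by a factor $\theta$ multiplies its supremum by at most $\theta^{n+d(a)}$. So in \eqref{region}
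\[
|\Sigma_n(a,\ell)|\leq3(2\theta)^{d(a)}\binom{n+r+\sqrt q-1}{n}\big(2m\theta\sqrt q\big)^n,\qquad r=d(\mathrm{rad}(a\ell)).
\]
For $n=0$ and $a\neq1$ this bound follows from Weil's theorem.

Our choice of $\theta$ gives $2m\theta\sqrt q\,|v|\leq1/2$. Hence the sum over $n$ in \eqref{rest} converges absolutely, and it is at most
\[
3(2\theta)^{d(a)}2^{r+\sqrt q}\ll(4\theta)^{d(a)}2^{d(\mathrm{rad}(\ell))}.
\]
We also have $4\theta|v|\leq q^{-1/2}$. By \eqref{local}, the series \eqref{rest} is majorized term by term by a constant times the expansion of
\[
\prod_P\Big(1+O\big((16q)^{-d(P)}\big)\Big)\prod_P\Big(1+O\big((8q)^{-d(P)}\big)\Big),
\]
which converges. Thus $G-G_1$ extends to a function which is continuous in \eqref{region} and holomorphic in its interior.

\subsection{Proof of Theorem \ref{negative}}

Cauchy's formula gives, at first for small $v$,
\[
\sum_{D\in\cH_n}\cL(v,\chi_D)^{-m}=\frac1{2\pi i}\oint_{|u|=q^{-2}}G(u,v)\frac{du}{u^{n+1}}.
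\]
The left hand side is holomorphic for $|v|<q^{-1/2}$, so the identity persists at $v=q^{-1/2-\beta}$. We move the contour to $|u|=\theta q^{-1/2}$. The only pole crossed is that of \eqref{f1} at $u=1/q$, where the Euler product equals $\mathcal{A}_m(\beta)$. We obtain
\[
\sum_{D\in\cH_n}L(\tfrac12+\beta,\chi_D)^{-m}=q^n\Big(1-\frac1q\Big)\mathcal{A}_m(\beta)+O\big(\theta^{-n}q^{n/2}\big).
\]
It remains to take $n=2g+1$ and divide by $|\cH_n|=q^n(1-1/q)$.\qed

\section{Moments of the partial Hadamard product}

Here we prove Theorem \ref{hadamard}. The factor of $P_X(\chi_D)^{-k}$ at $P$ depends only on $\chi_D(P)\in\{0,\pm1\}$. It equals $1$ when $\chi_D(P)=0$, and $1+O(|P|^{-1/2})$ otherwise. We can therefore write
\[
P_X(\chi_D)^{-k}=\prod_{d(P)\leq X}\Big(1+\alpha(P)\chi_D(P)+\alpha(P^2)\chi_D(P^2)\Big)=\sum_\ell\alpha(\ell)\chi_D(\ell),
\]
where $\alpha$ is multiplicative and $\alpha(P),\alpha(P^2)\ll|P|^{-1/2}$.

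Let $n=2g+1$ and $t=1-q^{-c/4}$. Bounding one term of a binomial series by its sum, we have
\[
\binom{n+r+\sqrt q-1}{n}\leq t^{-n}(1-t)^{-r-\sqrt q}\ll t^{-2g}q^{cr/4}.
\]
Now $Z_X(\chi_D)^k=L(\frac12,\chi_D)^kP_X(\chi_D)^{-k}$. Applying Theorem \ref{general} to each $\ell$, with $\rho$ trivial of dimension $k$ and $m=1$, gives
\begin{align*}
\av{\mu(D)Z_X(\chi_D)^k}&\ll t^{-2g}4^{kg}q^{-g}\sum_\ell|\alpha(\ell)|\,|\mathrm{rad}(\ell)|^{c/4}\\
&\ll t^{-2g}4^{kg}q^{-g}\exp\bigg(O\Big(\sum_{d(P)\leq X}|P|^{-1/2+c/4}\Big)\bigg).
\end{align*}
The sum over $P$ is $O(q^{(2+c)X/4})=O(g^{1-c^2/4})$ by the assumption on $X$. The exponential is thus $O_\varepsilon(q^{\varepsilon g})$, and the theorem follows.\qed

\end{document}
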